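\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Gap}{Gap}
\DeclareMathOperator{\osc}{osc}

\title{Singular integrals and uniform rectifiability in metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The David--Semmes characterization of uniform rectifiability by singular integrals is extended to arbitrary metric spaces, in all dimensions. An Ahlfors regular space has integer dimension and is uniformly rectifiable if and only if its Riesz transforms are $L^2$ bounded in every bi-Lipschitz embedding into a normed space. For a generic metric in the bi-Lipschitz class, one scalar operator already decides the question. A third equivalent condition is that all bi-Lipschitz equivalent metrics have approximate midpoints at most locations and scales. In dimension one it is enough to test the original metric, while the Heisenberg group shows that this is false in general.
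\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Quantitative rectifiability, including Jones' traveling salesman theorem \cite{Jo90}, grew out of the problem of describing the sets on which singular integrals are bounded. In Euclidean space the answer is the following theorem. The terms in it are recalled in subsection \ref{definitions}.

\begin{thm}[David, David--Semmes, \cite{Da91,DS91}]\label{euclidean}
Let $0<n<N$ be integers and let $E\subset\RR^N$ be closed and Ahlfors $n$-regular. Consider the kernels $k(x-y)$, where $k$ is odd and smooth on $\RR^N\setminus\{0\}$ and $|\nabla^jk(x)|\leq C_j|x|^{-n-j}$ for all $j\geq0$.
\begin{itemize}
\item[(A)] If $E$ is uniformly rectifiable, then all these kernels are bounded on $L^2(\cH^n|_E)$.
\item[(B)] If all these kernels are bounded on $L^2(\cH^n|_E)$, then $E$ is uniformly rectifiable.
\end{itemize}
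\end{thm}

Mattila, Melnikov and Verdera \cite{MMV} for $n=1$, and Nazarov, Tolsa and Volberg \cite{NTV} for $n=N-1$, showed that the Riesz kernel $x/|x|^{n+1}$ alone suffices in (B).

Much of the geometric side of this theory has been carried over to metric spaces. Hahlomaa \cite{Ha07} and Schul \cite{Sc07} proved traveling salesman theorems for $1$-regular spaces; see also \cite{FV}. G.~C.~David and Schul proved one in the graph inverse limits of Laakso and Cheeger--Kleiner \cite{DSc17}, and later gave a sharp necessary condition for doubling curves \cite{DSc21}. In all dimensions, Bate, Hyde and Schul \cite{BHS} showed that big pieces of Lipschitz images, the bilateral weak geometric lemma and corona decompositions remain equivalent.

On the analytic side there are versions of (A) for curves in particular spaces, such as regular curves in the Heisenberg group \cite{FO} and smooth curves in dual Banach spaces \cite{Zi}. We know of no earlier version of either half of Theorem \ref{euclidean} for general metric spaces. Here we prove both halves, in every dimension.

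Our starting point is the use of monotone geodesics in \cite{DSc17}. The spaces there carry a Lipschitz height function $\pi_0$, and the part of lines is played by geodesics on which $\pi_0$ is an isometry. These curves remain geodesics when $d(x,y)$ is replaced by $d(x,y)+|\pi_0(x)-\pi_0(y)|$. Distinct points of equal height, however, are joined by no geodesic of the new metric, because the fibers of $\pi_0$ contain no curves. We will see that a defect of this kind can be produced in every regular space that is not uniformly rectifiable, and that singular integrals detect it.

\subsection{The spaces, the operators, and notation}\label{definitions}
Balls are closed unless stated otherwise, and $\lambda B(x,r)=B(x,\lambda r)$. Throughout, $(X,d)$ is a complete metric space with more than one point and $\mu$ is an \emph{Ahlfors $s$-regular} Borel measure on it, for some real $s>0$:
$$C_0^{-1}r^s\leq\mu(B(x,r))\leq C_0r^s\qquad(x\in X,\ 0<r<\diam X).$$
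We call $s$ and $C_0$ the \emph{data}. The constants implicit in $\lesssim$ and $\approx$ may always depend on them.

\begin{definition}
The space $X$ is \emph{uniformly rectifiable} if $s$ is an integer $n$ and there are $\theta,L>0$ such that every ball $B(x,r)$ with $r<\diam X$ contains a compact set of measure at least $\theta r^n$ that is $L$-bi-Lipschitz to a subset of $\RR^n$.
\end{definition}

Given a kernel with $|K(x,y)|\lesssim d(x,y)^{-s}$, put
$$T_\delta h(x)=\int_{d(x,y)>\delta}K(x,y)h(y)\,d\mu(y),\qquad T_*h=\sup_{\delta>0}|T_\delta h|.$$
Let $\|K\|=\sup_\delta\|T_\delta\|_{L^2(\mu)\to L^2(\mu)}$. We call $K$ \emph{$L^2$ bounded} if $\|K\|<\infty$.

A metric $\rho$ on $X$ is \emph{$L$-equivalent} if $L^{-1}d\leq\rho\leq Ld$. Let $\cM$ be the set of metrics that are $L$-equivalent for some $L$. It is complete in the distance $\sup_{x\neq y}|\log(\rho(x,y)/\rho'(x,y))|$. For $\rho\in\cM$ and Lipschitz $f:X\to\RR$, define the \emph{Riesz kernel}
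$$R_{\rho,f}(x,y)=\frac{f(x)-f(y)}{\rho(x,y)^{s+1}}.$$
These are exactly the kernels $\xi(x-y)/\|x-y\|^{s+1}$ obtained from a bi-Lipschitz embedding of $X$ into a normed space and a bounded linear functional $\xi$. To see this, embed $(X,\rho)$ isometrically in $\ell_\infty$ and add a small multiple of $f$ as a further coordinate.

Finally, the failure of two distinct points to have a midpoint is measured by
$$m_\rho(y,z)=\min_{w\in X}\frac{\max\{\rho(y,w),\rho(w,z)\}}{\rho(y,z)}-\frac12\ \in\ \Big[0,\frac12\Big].$$
We call $(y,z)$ an \emph{$\epsilon$-gap} of $\rho$ if $m_\rho(y,z)>\epsilon$. The Carleson constant of the set of $\epsilon$-gaps is
$$\Gap(\rho,\epsilon)=\sup_{x\in X,\,r>0}\ \frac1{r^s}\iint_{B(x,r)^2\cap\{m_\rho>\epsilon\}}\frac{d\mu(y)\,d\mu(z)}{d(y,z)^s}.$$

\subsection{Main results}
The first theorem corresponds to part (A). The Riesz kernels are the case $\Omega(t)=t$. No smoothness is asked of the metric.

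\begin{thm}\label{upperbound}
Let $X$ be uniformly rectifiable of dimension $n$. Let $\rho$ be an $L$-equivalent metric, $f:X\to\RR^k$ a Lipschitz map, and $\Omega:\RR^k\to\RR$ a smooth odd function. Then
\begin{equation}\label{kernel}
K(x,y)=\frac1{\rho(x,y)^n}\,\Omega\Big(\frac{f(x)-f(y)}{\rho(x,y)}\Big)
\end{equation}
is $L^2$ bounded. The bound depends only on $L$, $\Lip f$, $\Omega$, the data, and the uniform rectifiability constants.
\end{thm}

The second theorem contains part (B). In it, $s$ is not assumed to be an integer.

\begin{thm}\label{main}
The following are equivalent.
\begin{enumerate}[(a)]
\item $X$ is uniformly rectifiable.
\item $R_{\rho,f}$ is $L^2$ bounded for every $\rho\in\cM$ and every Lipschitz $f:X\to\RR$.
\item For all $L\geq1$ and $\epsilon>0$, the supremum of $\Gap(\rho,\epsilon)$ over $L$-equivalent metrics $\rho$ is finite.
\end{enumerate}
Moreover, if $X$ is not uniformly rectifiable, then there is a Lipschitz function $f$ for which $\{\rho\in\cM:\|R_{\rho,f}\|<\infty\}$ is meager in $\cM$.
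\end{thm}

It is necessary to vary the metric. For (c) this is shown by the Ahlfors regular spaces of dimension greater than one in \cite{DSc17}, which are geodesic and so have no gaps. For (b) it is shown by the Heisenberg group; see Section \ref{counterexample}. In the dimension of the traveling salesman theorem, however, the original metric suffices for (b).

\begin{thm}\label{dimone}
Let $s=1$, and regard $X$ as a subset of $\ell_\infty$. The following are equivalent.
\begin{enumerate}[(a)]
\item $X$ is uniformly rectifiable.
\item $(f(x)-f(y))/d(x,y)^2$ is $L^2$ bounded for every Lipschitz $f:X\to\RR$.
\item There is $C$ such that each ball $B(x,r)$ of $X$ lies on a curve in $\ell_\infty$ of length at most $Cr$.
\end{enumerate}
\end{thm}

We do not decide whether the original metric suffices in dimensions two and three. The theorems of \cite{MMV,NTV}, which use only the Euclidean metric and linear $f$, are neither used nor recovered.

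Theorem \ref{upperbound} rests on an exact formula for the length of a metric curve in terms of triangle excess (Lemma \ref{identity}). The converse has two main steps. First, the gaps of a metric can be stretched independently of one another, so $L^2$ bounds limit their number. Second, we choose coordinate functions on $X$ greedily, in such a way that each new coordinate creates a gap in an auxiliary metric. Few coordinates are therefore needed, and a big piece of $X$ embeds in a Euclidean space.

\section{Preliminaries}

\subsection{Basic lemmas}
The space $X$ is doubling and its balls are compact. By regularity there is also $\kappa\in(0,1/2]$, depending only on the data, such that
\begin{equation}\label{perfect}
B(x,r)\setminus B(x,\kappa r)\neq\emptyset\qquad(x\in X,\ 0<r<\diam X).
\end{equation}

A \emph{pair} is $P=(y_P,z_P)\in X^2$ with $|P|:=d(y_P,z_P)>0$. We say that $(p,q)$ is \emph{$\eta$-close} to $P$ if $d(p,y_P)$ and $d(q,z_P)$ are at most $\eta|P|$, and \emph{close} if this holds with $\eta=1/100$. For $A\geq4$, a family of pairs is \emph{$A$-sparse} if any two distinct members with $|P'|\leq|P|$ satisfy
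\begin{equation}\label{sparse}
|P'|<|P|/A\qquad\text{or}\qquad d(y_P,y_{P'})>A|P|.
\end{equation}
\emph{Sparse} means $4$-sparse. A sparse family in a ball has finitely many members above any given size, so it can be listed in order of nonincreasing size.

\begin{lemma}\label{discretize}
Every set $\cP$ of pairs contains $N$ $A$-sparse families such that each element of $\cP$ is close to a member of one of them. Here $N$ depends only on $A$ and the data.
\end{lemma}
\begin{proof}
Take a maximal subfamily whose distinct members satisfy
$$\max\{d(y_P,y_{P'}),d(z_P,z_{P'})\}>\min\{|P|,|P'|\}/100.$$
It is countable, and each element of $\cP$ is close to one of its members. The members that violate \eqref{sparse} together with a given $P$ lie within $2A^2|P|$ of $y_P$ and are $|P|/(100A)$-separated in $X^2$. By doubling there are boundedly many of them, so a greedy coloring gives the required families.
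\end{proof}

\begin{lemma}\label{sums}
Let $\rho$ be $L$-equivalent.
\begin{enumerate}[(a)]
\item If $\sum|P|^s\leq Mr^s$ for every $r$ and every $A$-sparse family of $\epsilon$-gaps in a ball of radius $r$, then $\Gap(\rho,\epsilon)\lesssim_AM$.
\item Every sparse family of $\epsilon$-gaps in a ball of radius $r$ satisfies $\sum|P|^s\lesssim_{L,\epsilon}\Gap(\rho,\epsilon/2)\,r^s$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $\eta\leq1/100$, the pairs $\eta$-close to $P$ have mass $\approx_\eta|P|^s$ for the measure $d(y,z)^{-s}d\mu\,d\mu$. With Lemma \ref{discretize} this gives (a). For a sparse family these neighborhoods are disjoint. If $\eta$ is a small multiple of $\epsilon/L^2$, the triangle inequality shows that every pair $\eta$-close to an $\epsilon$-gap is an $(\epsilon/2)$-gap. This gives (b).
\end{proof}

\subsection{Results from the literature}
A kernel is \emph{standard with constant $C_K$} if it is antisymmetric, $|K(x,y)|\leq C_Kd(x,y)^{-s}$, and
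$$|K(x,y)-K(x',y)|\leq C_K\frac{d(x,x')}{d(x,y)^{s+1}}\qquad\text{when }d(x,x')\leq d(x,y)/2.$$
The kernels \eqref{kernel} are standard. We use the following results.

\begin{enumerate}[(I)]
\item\label{CZ} \emph{Calder\'on--Zygmund theory} \cite[Chapter I]{St}. For a standard kernel, $T_*$ is of strong type $(2,2)$ and weak type $(1,1)$, with norms $\lesssim C_K+\|K\|$.
\item\label{T1} \emph{The $T(1)$ theorem} \cite{DJS,Ch}. If a standard kernel vanishes when $d(x,y)$ is sufficiently small or sufficiently large, and $T$ is its integral operator, then $\|T\|_{L^2\to L^2}\lesssim C_K+\|T1\|_{\mathrm{BMO}}$.
\item\label{CMM} \emph{The Coifman--McIntosh--Meyer theorem} \cite{CMM}. There is an absolute $C$ such that, for Lipschitz $A:\RR\to\RR$, the kernel $\frac1{x-y}\exp\big(i\frac{A(x)-A(y)}{x-y}\big)$ on $\RR$ has norm at most $C(1+\Lip A)^C$.
\item\label{LCV} \emph{The local convexity criterion} \cite[Corollary I.2.10 and Theorem I.1.57]{DS93}. Let $E\subset\RR^N$ be closed, unbounded and $n$-regular, with $n$ an integer. For $\epsilon>0$ let $\mathcal A_\epsilon$ be the set of $(\xi,t)\in E\times(0,\infty)$ for which some $a,b\in E\cap B(\xi,t)$ have $\dist(\frac{a+b}2,E)\geq\epsilon t$. Suppose that $\mathcal A_\epsilon$ has $d\cH^n\,dt/t$-measure at most $C(\epsilon)r^n$ in every box $B(\xi_0,r)\times(0,r)$. Then for each $\alpha>0$ there is $L$ such that every set $E\cap B(\xi,r)$, after removal of a set of measure at most $\alpha r^n$, is $L$-bi-Lipschitz to a subset of $\RR^n$. The constant $L$ depends only on $\alpha$, $n$, $N$, the regularity constant and the function $C(\cdot)$.
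\item\label{schul} \emph{Schul's decomposition} \cite{Sc09}. For each $\alpha>0$ there is $M$ with the following property. For every $1$-Lipschitz map from $[0,1]$ to a metric space there are $M$ sets on which it is $M$-bi-Lipschitz, such that the image of the complement of their union has one-dimensional Hausdorff content at most $\alpha$.
\end{enumerate}

\part{The upper bound}

\section{A reduction}
The following form of the $T(1)$ theorem is in the spirit of David's big pieces method \cite{Da91}. We include the proof. For a standard kernel write
$$W(x;a,b)=\int_{a<d(x,y)\leq b}K(x,y)\,d\mu(y),\qquad S_r(x)=\sup_{a>0}|W(x;a,r)|.$$
If $B$ has radius $r$, then $S_r\leq2T_*1_{2B}$ on $B$.

\begin{lemma}\label{testing}
Let $K$ be standard. Suppose that in each ball $B$ of radius $r<\diam X$ we have $S_r\leq M$ on a set of measure at least $\theta\mu(B)$. Then $\|K\|\lesssim_\theta M+C_K$.
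\end{lemma}
\begin{proof}
Normalize so that $M+C_K=1$. By the kernel estimates, $W(x;a,b)$ changes by $O(1)$ if $a$ or $b$ is changed by a bounded factor, or if $x$ is moved a distance $O(a)$.

Use Christ's dyadic cubes \cite{Ch}. A cube $Q$ of side $\ell(Q)$ has diameter $\lesssim\ell(Q)$ and contains a ball of radius $\approx\ell(Q)$. Fix $0<a<b$, and let $\beta<\infty$ be the supremum, over cubes with $\ell(Q)\leq b$, of the average of $|W(\cdot\,;a,\ell(Q))|$ over $Q$.

Each $Q$ contains a set $G$ with $\mu(G)\geq c\theta\mu(Q)$ on which $S_{\ell(Q)}\lesssim1$. Let $\{Q_i\}$ be the maximal subcubes of $Q$ that miss $G$. The parent of $Q_i$ meets $G$, so
$$|W(x;a,\ell(Q))|\leq|W(x;a,\ell(Q_i))|+C\qquad(x\in Q_i).$$
Almost every other point $x$ of $Q$ is in the closure of $G$, and there $|W(x;a,\ell(Q))|\leq C$. Thus $\beta\leq C+(1-c\theta)\beta$, and $\beta\lesssim1/\theta$.

On a ball of radius $r$, the scales above $r$ contribute a constant plus $O(1)$ to $W(\cdot\,;a,b)$. The scales below $r$ contribute a function whose modulus has average $O(1+\beta)$. Hence $\|W(\cdot\,;a,b)\|_{\mathrm{BMO}}\lesssim_\theta1$.

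Now truncate $K$ at scales $a$ and $b$ by Lipschitz cutoff functions of $d(x,y)$. The new kernel is standard and has $T1=W(\cdot\,;a,b)+O(1)$, so (\ref{T1}) bounds it uniformly in $a$ and $b$. Let $b\to\infty$. The difference between the sharp and Lipschitz truncations at scale $a$ is dominated by the Hardy--Littlewood maximal operator, and the lemma follows.
\end{proof}

\section{Metrics on the line}
In this section, $\rho$ is a metric on $\RR$ with $\rho(x,y)\leq|x-y|$, and all constants are absolute. Let $\ell:\RR\to\RR$ be a nondecreasing $1$-Lipschitz function such that $\ell(y)-\ell(x)$ is the $\rho$-length of $[x,y]$. For $a<b$ put
$$e(a,b)=\frac1{b-a}\int_a^b\big(\rho(a,u)+\rho(u,b)-\rho(a,b)\big)\,du\geq0.$$
Define a measure on the set of open intervals $J=(a,b)$ by $d\nu=2e(a,b)(b-a)^{-2}\,da\,db$.

Schul \cite{Sc07} bounded such integrals of the triangle excess by the length. We need an identity. The count in its proof is the one familiar from the analysis of quicksort.

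\begin{lemma}\label{identity}
For $x<y$,
$$\ell(y)-\ell(x)=\rho(x,y)+\nu\{J\subset[x,y]\}+E_1(x,y),$$
where
$$E_1(x,y)=e(x,y)+\int_x^y\Big(\frac{e(x,u)}{u-x}+\frac{e(u,y)}{y-u}\Big)\,du.$$
\end{lemma}
\begin{proof}
By scaling, assume $[x,y]=[0,1]$. Insert independent uniformly distributed points $U_1,U_2,\dots$ one at a time. The lengths of the inscribed polygons increase almost surely from $\rho(0,1)$ to $\ell(1)-\ell(0)$. Each interval $(a,b)$ that ever appears in the partition is later split at a uniformly distributed point, with expected gain $e(a,b)$. So the total gain is the expected sum of $e$ over all intervals that appear.

The interval $(0,1)$ always appears. The interval $(0,U_j)$ appears if it contains no earlier point. The intervals $(0,u)$ therefore appear with intensity $\sum_{j\geq1}(1-u)^{j-1}\,du=du/u$, and similarly at the other end. An interval with endpoints $U_i$ and $U_j$, $i<j$, appears if it contains none of the other $j-2$ points present at time $j$. Interior intervals therefore appear with intensity
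$$\sum_{j\geq2}2(j-1)\big(1-(b-a)\big)^{j-2}\,da\,db=\frac{2\,da\,db}{(b-a)^2}.\qedhere$$
\end{proof}

It follows that $\rho(x,y)/|x-y|$ is a difference quotient plus a monotone function of the scale, up to an error that is absolutely summable over scales.

\begin{lemma}\label{decomposition}
For each compact interval $I$ there are a $65$-Lipschitz function $A_1:\RR\to\RR$, a set $I'\subset I$ with $|I\setminus I'|\leq|I|/8$, and for each $x\in I'$ a nonincreasing function $r\mapsto D_r(x)\in[0,32]$, such that
\begin{equation}\label{error}
\int_I\Big|\frac{\rho(x,y)}{|x-y|}-\frac{A_1(x)-A_1(y)}{x-y}-D_{|x-y|}(x)\Big|\,\frac{dy}{|x-y|}\leq C\qquad(x\in I').
\end{equation}
\end{lemma}
\begin{proof}
Restrict $\nu$ to subintervals of $I$. By Lemma \ref{identity} its mass is at most $|I|$. Extend $E_1$ symmetrically, and write $[x,y]$ for the interval with endpoints $x,y$ in either order. Since $\int_u^\infty(y-x)^{-2}dy=(u-x)^{-1}$ for $x<u$, Fubini's theorem gives
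$$\iint_{I\times I}\frac{E_1(x,y)}{|x-y|^2}\,dx\,dy\lesssim|I|.$$

For $r\geq0$ let
$$D_r(x)=\int_{\{|J|>r\}}\frac{1_J(x)}{|J|}\,d\nu(J),$$
so that $\int D_0\leq|I|$. Then
$$\nu\{J\subset[x,y]\}=\int_{[x,y]}D_0\ -\ |x-y|\,D_{|x-y|}(x)+E_2(x,y),$$
where $E_2=\int q_J\,d\nu(J)$ and
$$q_J(x,y)=1_{\{J\subset[x,y]\}}-\frac{|J\cap[x,y]|}{|J|}+\frac{|x-y|}{|J|}\,1_J(x)\,1_{\{|J|>|x-y|\}}.$$
If $J$ contains both or neither of $x$ and $y$, then $q_J(x,y)=0$. Otherwise $|q_J(x,y)|\leq\min\{1,|x-y|/|J|\}$. The integral of this minimum against $|x-y|^{-2}$ over $J\times J^c$ is finite and independent of $J$. Hence $\iint_{I\times I}|E_2|\,|x-y|^{-2}\lesssim|I|$.

Next take the Calder\'on--Zygmund decomposition of $D_0$ on $I$ at height $32$. This gives disjoint intervals $Q$ of total length at most $|I|/32$ on which $D_0$ has average at most $64$, with $D_0\leq32$ almost everywhere outside them. Let $\tilde D$ be obtained from $D_0$ by averaging over each $Q$. For $x\notin\bigcup2Q$, the quantity $E_3(x,y)=\int_{[x,y]}(D_0-\tilde D)$ has modulus at most $64|Q|$ if $y\in Q$, and vanishes if $y$ is in no $Q$. Therefore
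$$\int_{I\setminus\bigcup2Q}\int_I\frac{|E_3(x,y)|}{|x-y|^2}\,dy\,dx\lesssim\sum_Q|Q|\leq|I|.$$

Let $A_1$ be a primitive of $\ell'-\tilde D$. The integrand in \eqref{error} equals $|E_1+E_2+E_3|\,|x-y|^{-2}$. The intervals $2Q$ have total length at most $|I|/16$, and Chebyshev's inequality finishes the proof.
\end{proof}

\begin{prop}\label{line}
Let $A:\RR\to\RR$ be Lipschitz, $\lambda\in\RR$, and $\Lambda=1+\Lip A+|\lambda|$. Then the kernel
$$K(x,y)=\frac1{x-y}\exp\Big(i\,\frac{A(x)-A(y)}{x-y}+i\lambda\,\frac{\rho(x,y)}{|x-y|}\Big)$$
on $\RR$ satisfies $\|K\|\leq C\Lambda^C$.
\end{prop}
\begin{proof}
This kernel is standard with constant $\lesssim\Lambda$. Fix an interval $B$ and apply Lemma \ref{decomposition} to $I=2B$. Let $\tilde K$ be the kernel in (\ref{CMM}) for the function $A+\lambda A_1$, and let $\tilde T_*$ be its maximal operator. For $x\in I'$, \eqref{error} gives
$$|T_\delta1_I(x)|\leq C|\lambda|+\Big|\int_{I\cap\{|x-y|>\delta\}}e^{i\lambda D_{|x-y|}(x)}\tilde K(x,y)\,dy\Big|.$$
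The function $r\mapsto e^{i\lambda D_r(x)}$ has total variation at most $32|\lambda|$. Integrating by parts in $r=|x-y|$, we bound the last term by $(1+32|\lambda|)\tilde T_*1_I(x)$.

By (\ref{CZ}) and (\ref{CMM}), $\tilde T_*1_I\leq C\Lambda^C$ outside a set of measure $|I|/8$. So $T_*1_{2B}\leq C\Lambda^C$ on at least half of $B$, and Lemma \ref{testing} applies.
\end{proof}

\section{Proof of Theorem \ref{upperbound}}

\subsection{The case $X=\RR^n$}
Let $d$ be the Euclidean metric, $\mu$ Lebesgue measure, and $\rho$ any $L$-equivalent metric. We use the method of rotations. In polar coordinates,
$$T_\delta h(x)=\frac12\int_{S^{n-1}}\int_{|t|>\delta}K(x,x+t\omega)\,|t|^{n-1}h(x+t\omega)\,dt\,d\omega.$$
By the theorems of Minkowski and Fubini, it suffices to bound the kernel $K(a,b)|a-b|^{n-1}$ uniformly on all lines, each identified with $\RR$ by arc length. As $\Omega$ is odd, this kernel is
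$$\frac1{a-b}\,\Psi\Big(\frac{f(a)-f(b)}{a-b},\frac{\rho(a,b)}{|a-b|}\Big),\qquad\Psi(u,v)=v^{-n}\,\Omega(u/v).$$
Only the values of $\Psi$ on $\{|u|\leq\Lip f,\ L^{-1}\leq v\leq L\}$ matter, so we may replace $\Psi$ by a smooth function of compact support. Its Fourier transform then decays faster than any power. Fourier inversion and Proposition \ref{line}, applied to $\rho/L$, give the bound.

\subsection{The general case}
Fix a ball $B$ of radius $r<\diam X$, a compact set $Z\subset B$ with $\mu(Z)\geq\theta r^n$, and a bi-Lipschitz map $\phi:Z\to\RR^n$. The measure $\phi_*(\mu|_Z)$ has bounded density.

Embed $(X,\rho)$ isometrically in $\ell_\infty$. Extend $\phi^{-1}$ and $f\circ\phi^{-1}$ to Lipschitz maps $\psi:\RR^n\to\ell_\infty$ and $\tilde f:\RR^n\to\RR^k$. The metric
$$\tilde\rho(u,v)=\max\{\|\psi(u)-\psi(v)\|,\,c|u-v|\}$$
is equivalent to the Euclidean one, and for small $c$ it agrees with $\rho$ on $\phi(Z)$. The kernel $\tilde K$ formed from $\tilde\rho$ and $\tilde f$ thus satisfies $\tilde K(\phi(x),\phi(y))=K(x,y)$ on $Z$. By the previous case, (\ref{CZ}) applies to its maximal operator $\tilde T_*$.

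For $y\in2B$ let $t_y=\dist(y,Z)$, and let $\pi(y)$ be a Borel choice of nearest point in $Z$. Let $\sigma_y$ be the uniform probability measure on $B(\phi(\pi(y)),t_y)\subset\RR^n$, which is a point mass if $y\in Z$. Then $\sigma=\int_{2B}\sigma_y\,d\mu(y)$ is absolutely continuous and has mass $\mu(2B)$. For $x\in Z$ and $\delta>0$, we compare
$$K(x,y)1_{\{d(x,y)>\delta\}}\qquad\text{with}\qquad\int_{|u-\phi(x)|>\delta}\tilde K(\phi(x),u)\,d\sigma_y(u).$$

Fix a large constant $C_1$. If $d(x,y)>C_1t_y$, then every $u$ in the support of $\sigma_y$ satisfies $|u-\phi(x)|\approx d(x,y)$. Also, both $K(x,y)$ and $\tilde K(\phi(x),u)$ are within $Ct_y\,d(x,y)^{-n-1}$ of $K(x,\pi(y))$. The two truncations agree unless $d(x,y)\approx\delta$, and such $y$ contribute $O(1)$ in total.

If instead $t_y\leq d(x,y)\leq C_1t_y$, then the first quantity is $O(t_y\,d(x,y)^{-n-1})$ and the second has modulus at most $\tilde T_*\sigma_y(\phi(x))$. Altogether,
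\begin{equation}\label{transfer}
T_*1_{2B}(x)\lesssim1+\tilde T_*\sigma(\phi(x))+\int_{2B\setminus Z}H_y(x)\,d\mu(y)\qquad(x\in Z),
\end{equation}
where
$$H_y(x)=\frac{t_y}{d(x,y)^{n+1}}+1_{B(y,C_1t_y)}(x)\,\tilde T_*\sigma_y(\phi(x)).$$

We have $\int_ZH_y\,d\mu\lesssim1$. For the first term, use $d(x,y)\geq t_y$. For the second, use Cauchy--Schwarz and the fact that the density of $\sigma_y$ has $L^2$ norm $\approx t_y^{-n/2}$. Now \eqref{transfer}, the weak type inequality for $\tilde T_*$ and Chebyshev's inequality show that $T_*1_{2B}\lesssim1$ on half of $Z$. Lemma \ref{testing} completes the proof.\qed

\section{Counterexample for a fixed metric}\label{counterexample}
Let $\mathbb H$ be the Heisenberg group, with coordinates $w=(x,y,t)$ and left-invariant fields $Y_1=\partial_x-\frac y2\partial_t$ and $Y_2=\partial_y+\frac x2\partial_t$. Give it the metric $d(p,q)=N(p^{-1}q)$, where $N=((x^2+y^2)^2+16t^2)^{1/4}$. Lebesgue measure is $4$-regular, and $\mathbb H$ is purely $4$-unrectifiable \cite{AK}.

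\begin{prop}
The kernel $R_{d,f}$ is $L^2$ bounded for every Lipschitz $f:\mathbb H\to\RR$.
\end{prop}
\begin{proof}
Let $g=N^{-5}$. Euler's identity gives $Y_1(xg)+Y_2(yg)+\partial_t(2tg)=-g$. Since $\partial_t=[Y_1,Y_2]$, we have $g=Y_1k_1+Y_2k_2$ away from the origin, where
$$k_1=-xg-Y_2(2tg),\qquad k_2=-yg+Y_1(2tg).$$
These functions are smooth away from the origin, homogeneous of degree $-4$, and odd under $(x,y,t)\mapsto(-x,-y,t)$. The corresponding maximal convolution operators are therefore bounded on $L^2$ \cite[Chapters I and XIII]{St}.

The derivatives $Y_jf$ are bounded. Integrating by parts with smooth cutoffs at scales $a$ and $r$, we get
$$W(p;a,r)=\sum_{j=1}^2\int_{a<N(w)\leq r}k_j(w)\,(Y_jf)(pw)\,dw+O(\Lip f),$$
because the error terms live on two dyadic annuli, where their integrands are $O(N^{-4}\Lip f)$. Hence $\int_BS_r^2\,d\mu\lesssim(\Lip f)^2\mu(B)$ for every ball $B$ of radius $r$. Apply Lemma \ref{testing}.
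\end{proof}

\part{The converse}

\section{A function that oscillates everywhere}
This is the function that appears in the last statement of Theorem \ref{main}.

\begin{lemma}\label{function}
There is a $4$-Lipschitz function $f_0:X\to\RR$ with $\osc_{B(x,r)}f_0\gtrsim r$ for all $x\in X$ and $0<r<\diam X$. Consequently, for such $x,r$ and all $c\in\RR$,
\begin{equation}\label{variance}
\int_{B(x,r)}|f_0-c|^2\,d\mu\gtrsim r^{s+2}.
\end{equation}
\end{lemma}
\begin{proof}
Fix $r_0<\diam X$ and let $r_j=(\kappa/10)^jr_0$. Let $Z_j$ be a maximal $10r_j$-separated set. Start with $f=0$. At step $j\geq0$, consider each $z\in Z_j$ for which $|f-f(z)|\leq\kappa r_j$ on $B(z,3r_j)$. On that ball, replace $f$ by
$$\max\{f,\ f(z)+r_j-d(\cdot,z)\}.$$
This raises $f$ by at most $2r_j$, and changes it only in $B(z,2r_j)$.

After step $j$, the oscillation on $B(z,3r_j)$ is at least $\kappa r_j$ for every $z\in Z_j$. For a modified ball, this is seen by comparing $z$ with a point of $B(z,r_j)\setminus B(z,\kappa r_j)$. All later steps together raise $f$ by less than $\kappa r_j/2$. So the limit function has oscillation at least $\kappa r_j/2$ on every ball of radius $13r_j$.

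Fix $p,q\in X$. A step with $r_j\geq d(p,q)$ preserves the inequality $|f(p)-f(q)|\leq d(p,q)$: if it changes either value, then both points lie in the same ball $B(z,3r_j)$. The remaining steps change the difference by at most $3d(p,q)$. So the limit is $4$-Lipschitz.

If $X$ is bounded, take $r_0=\frac12\diam X$. Otherwise let $r_0\to\infty$, subtract constants, and pass to a locally uniform subsequential limit. For \eqref{variance}, note that $|f_0-c|\gtrsim r$ at some point of $B(x,r/2)$, and hence on a ball of radius $\approx r$ inside $B(x,r)$.
\end{proof}

\section{Stretching the gaps}

\begin{prop}\label{stretch}
Let $\rho$ be $L$-equivalent and $0<\tau\leq1$. Suppose that $\|R_{\rho',f_0}\|\leq M$ for every metric $\rho'$ with $\rho\leq\rho'\leq(1+\tau)\rho$. Then $\Gap(\rho,\epsilon)\lesssim_{L,\tau,\epsilon}M^2$ for each $\epsilon>0$.
\end{prop}

The use of random signs below follows \cite{DS91}. Functions like $g_P$ appear in the characterization of length spaces by their Lipschitz functions \cite{GPR}.

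\begin{proof}
Assume $\epsilon<1/2$, and let constants depend on $L,\tau,\epsilon$. Let $\cP$ be a finite $A$-sparse family of $\epsilon$-gaps in a ball $B$ of radius $r$, where $A=A(L,\epsilon)$ is large. By Lemma \ref{sums}(a), it is enough to show that $\sum_\cP|P|^s\lesssim M^2r^s$.

For $P=(y,z)\in\cP$, put $D=\rho(y,z)$ and
$$u=\Big(\tfrac{1+\epsilon}2D-\rho(y,\cdot)\Big)_+,\qquad v=\Big(\tfrac{1+\epsilon}2D-\rho(z,\cdot)\Big)_+,\qquad g_P=u-v.$$
Let $U=\{u>0\}$ and $V=\{v>0\}$. As $P$ is an $\epsilon$-gap, each $p\in U$ has $\rho(p,z)>(\frac12+\epsilon)D$. Therefore
\begin{equation}\label{UV}
\epsilon D/2<\rho(p,q)\leq3D\qquad(p\in U,\ q\in V).
\end{equation}

Define
$$e_P(p,q)=\big(|g_P(p)-g_P(q)|-\rho(p,q)\big)_+.$$
Since $u$ and $v$ are $1$-Lipschitz for $\rho$, we have $e_P\leq\rho$, and $e_P$ vanishes outside $(U\times V)\cup(V\times U)$. By \eqref{UV}, $e_P(p,q)>0$ implies that $d(p,q)\approx|P|$ and $d(p,y)\lesssim|P|$. So for large $A$ the sets $\{e_P>0\}\subset X^2$ are pairwise disjoint. The triangle inequality also gives
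\begin{equation}\label{elarge}
e_P(p,q)\geq\epsilon D/2\qquad\text{if }\rho(p,y)\leq\epsilon D/8\text{ and }\rho(q,z)\leq\epsilon D/8.
\end{equation}

For any subset $\cS\subset\cP$, let $\rho_\cS=\rho+\tau\sum_{P\in\cS}e_P$. By disjointness,
$$\rho_\cS(p,q)=(1-\tau)\rho(p,q)+\tau\max\Big\{\rho(p,q),\ \max_{P\in\cS}|g_P(p)-g_P(q)|\Big\}.$$
Thus $\rho_\cS$ is a metric, and it lies between $\rho$ and $(1+\tau)\rho$. Set
$$w_P=\rho^{-s-1}-(\rho+\tau e_P)^{-s-1}\geq0,\qquad K_P(p,q)=(f_0(p)-f_0(q))\,w_P(p,q).$$
Again by disjointness, $R_{\rho_\cS,f_0}=R_{\rho,f_0}-\sum_{P\in\cS}K_P$. Subtracting these identities for $\cS$ and its complement, we find that $\|\sum_\cP\pm K_P\|\leq2M$ for every choice of signs.

Apply this to the indicator function of a dilate of $B$ that contains all the sets $U$ and $V$, and average over the signs. With $h_P(p)=\int K_P(p,q)\,d\mu(q)$, we obtain
$$\sum_{P\in\cP}\|h_P\|_2^2\lesssim M^2r^s.$$

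It remains to show that $\|h_P\|_2^2\gtrsim|P|^s$. On the product of the two balls in \eqref{elarge} we have $w_P\gtrsim|P|^{-s-1}$. Since $w_P$ is symmetric and nonnegative, \eqref{variance} gives
$$\int h_P\cdot(f_0-f_0(y))\,d\mu=\frac12\iint|f_0(p)-f_0(q)|^2\,w_P(p,q)\,d\mu(p)\,d\mu(q)\gtrsim|P|^{s+1}.$$
The function $h_P$ vanishes outside $U\cup V$, so the left side is $\lesssim\|h_P\|_2\,|P|^{1+s/2}$. This completes the proof.
\end{proof}

\section{The construction of coordinates}\label{coordinates}
This section and the next prove the following.

\begin{prop}\label{geometric}
Suppose there are $0<\tau\leq1$ and finite constants $M(\epsilon)$ such that $\Gap(\rho,\epsilon)\leq M(\epsilon)$ for every $\epsilon>0$ and every metric $\rho$ with $d\leq\rho\leq(1+\tau)d$. Then $X$ is uniformly rectifiable.
\end{prop}

Fix a ball $B$ of radius $R<\diam X$. In these two sections, constants may depend on $\tau$ and $M(\cdot)$, but not on $B$.

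\begin{lemma}\label{embedding}
There are an integer $k\lesssim1$, a $\sqrt k$-Lipschitz map $\Phi:X\to\RR^k$, and a compact set $G\subset B$ with $\mu(G)\geq\mu(B)/2$, such that
$$|\Phi(p)-\Phi(q)|\geq d(p,q)/10\qquad(p,q\in G).$$
\end{lemma}
\begin{proof}
To each pair $P$ attach a function with two bumps of different heights:
$$\varphi_P=\max\Big\{0,\ \tfrac14|P|-d(\cdot,y_P),\ \tfrac18|P|-d(\cdot,z_P)\Big\}.$$
It is $1$-Lipschitz, takes values in $[0,|P|/4]$, and vanishes outside $B(y_P,2|P|)$.

Apply Lemma \ref{discretize} to the set of all pairs in $B$, obtaining sparse families $\cP_1,\dots,\cP_N$. Go through each $\cP_i$ in order of nonincreasing size. \emph{Select} $P$ if
$$|\varphi_{P'}(y_P)-\varphi_{P'}(z_P)|<|P|/8\qquad\text{for all previously selected }P'\in\cP_i.$$
Let $\cS_i$ be the set of selected pairs, and let $\cS=\bigcup_i\cS_i$.

Whether or not $P\in\cP_i$ is selected, some $\varphi_{P'}$ with $P'\in\cS_i$ differs by at least $|P|/8$ at its two points. Every pair in $B$ is close to a member of some $\cP_i$. Hence, for distinct $p,q\in B$,
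\begin{equation}\label{separate}
|\varphi_P(p)-\varphi_P(q)|\geq d(p,q)/10\qquad\text{for some }P\in\cS.
\end{equation}

We next show that few pairs are selected. Consider the metric
$$\rho_i(p,q)=d(p,q)+\tau\sup_{P\in\cS_i}|\varphi_P(p)-\varphi_P(q)|,$$
which lies between $d$ and $(1+\tau)d$. Let $P=(y,z)\in\cS_i$. At $(y,z)$ the supremum is exactly $|P|/8$. Indeed, $P$ contributes $|P|/8$, and earlier pairs contribute less by the selection rule. By \eqref{sparse}, the function of a later pair is either smaller than $|P|/16$ or zero at both $y$ and $z$. Thus
$$\rho_i(y,z)=(1+\tau/8)|P|\leq\tfrac98|P|.$$

Let $w\in X$. If $\varphi_P(w)=0$, then
$$\rho_i(y,w)+\rho_i(w,z)\geq|P|+\tau\big(\tfrac14+\tfrac18\big)|P|=\rho_i(y,z)+\tfrac\tau4|P|.$$
If $\varphi_P(w)>0$, then $w$ is at distance at least $\frac34|P|$ from one of $y$ and $z$. In both cases,
$$\max\{\rho_i(y,w),\rho_i(w,z)\}\geq\tfrac12\rho_i(y,z)+\tfrac\tau8|P|.$$
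So every member of $\cS_i$ is a $(\tau/10)$-gap of $\rho_i$. The hypothesis and Lemma \ref{sums}(b) give
\begin{equation}\label{few}
\sum_{P\in\cS}|P|^s\lesssim R^s.
\end{equation}

The last step is a coding argument in the style of \cite{Jo88}. Let $G$ be the set of points of $B$ that lie in at most $k$ of the open balls with center $y_P$ and radius $16|P|$, $P\in\cS$. It is compact. By \eqref{few}, we can choose $k\lesssim1$ so that $\mu(G)\geq\mu(B)/2$.

Put $B_P=B(y_P,5|P|)$, and keep only those $P\in\cS$ for which $B_P$ meets $G$. List them in order of nonincreasing size. If $P'$ comes before $P$ and $B_{P'}$ meets $B_P$, then $B_P\subset3B_{P'}$. Since $B_P$ contains a point of $G$, there are at most $k-1$ such $P'$. We can therefore color the pairs with $k$ colors so that balls $B_P$ of the same color are disjoint.

Let $\Phi_j$ be the supremum of $0$ and the functions $\varphi_P$ of color $j$. It is $1$-Lipschitz, and equals $\varphi_P$ on $B_P$ for each $P$ of that color. Let $\Phi=(\Phi_1,\dots,\Phi_k)$. Given distinct $p,q\in G$, take $P$ from \eqref{separate}. One of the two points is in $B(y_P,2|P|)$, and $d(p,q)\leq\frac{10}4|P|$. So both lie in $B_P$, and the lower bound follows.
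\end{proof}

\section{Convexity of the image and proof of Proposition \ref{geometric}}
Let $F=\Phi(G)$. For $0<\delta<1$, call a pair $(y,z)$ of points of $G$ \emph{$\delta$-bad} if
$$\dist\Big(\frac{\Phi(y)+\Phi(z)}2,F\Big)>\delta\,d(y,z).$$

\begin{lemma}\label{badpairs}
Every sparse family of $\delta$-bad pairs in a ball of radius $r$ satisfies $\sum|P|^s\lesssim_\delta r^s$.
\end{lemma}
\begin{proof}
Let $\lambda=\tau/\sqrt k$. The metric
$$\rho(p,q)=\big(d(p,q)^2+\lambda^2|\Phi(p)-\Phi(q)|^2\big)^{1/2}$$
lies between $d$ and $(1+\tau)d$. Put $\epsilon=\lambda^2\delta^2/24$. The members of the family that are $\epsilon$-gaps of $\rho$ are controlled by Lemma \ref{sums}(b).

For any other member $P=(y,z)$ there is a point $w$ with $\rho(y,w)$ and $\rho(w,z)$ both at most $(\frac12+\epsilon)\rho(y,z)$. We have $d(y,w)^2+d(w,z)^2\geq\frac12d(y,z)^2$. With the parallelogram law, this gives
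$$2\lambda^2\Big|\Phi(w)-\frac{\Phi(y)+\Phi(z)}2\Big|^2\leq\rho(y,w)^2+\rho(w,z)^2-\tfrac12\rho(y,z)^2\leq12\epsilon|P|^2.$$
So $\Phi(w)$ is within $\delta|P|/2$ of the midpoint. As $P$ is $\delta$-bad, it follows that $\dist(w,G)>\delta|P|/(2\sqrt k)$. Also $d(w,y)\leq2|P|$.

Associate to $P$ the ball with center $w$ and radius $\delta|P|/(4\sqrt k)$. Each of its points $x$ satisfies $\dist(x,G)\approx_\delta|P|$ and $d(x,y)\leq3|P|$. By sparseness and doubling, these balls have bounded overlap. Summing their measures proves the lemma.
\end{proof}

\begin{lemma}
The number $s$ is an integer.
\end{lemma}
\begin{proof}
For each $\delta=1/j$, $j\geq2$, apply Lemma \ref{discretize} to the set of $\delta$-bad pairs. By Lemma \ref{badpairs} and the Borel--Cantelli lemma, almost every point lies in only finitely many of the resulting balls $B(y_P,3|P|/\delta)$. Choose such a point $x\in G$ that is also a density point of $G$. Then for each $\delta=1/j$ and all sufficiently small $t$, the ball $B(x,t)$ contains no $\delta$-bad pair of size at least $\delta t$.

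Choose $t_i\to0$ so that the sets $(F-\Phi(x))/t_i$ converge locally to a closed set $F_\infty$. We may assume that the corresponding rescalings of $t_i^{-s}\Phi_*(\mu|_G)$ converge weakly. By the choice of $x$, the set $F_\infty$ contains the midpoint of any two of its points, so it is convex. Since $x$ is a density point and $\Phi$ is bi-Lipschitz on $G$, the limit measure is $s$-regular with support $F_\infty$. Thus $s$ is the Hausdorff dimension of a convex set.
\end{proof}

Write $n=s$. The set $F$ need not be regular, so we enlarge it before applying (\ref{LCV}).

By the $5r$-covering lemma there are points $x_i$, with $r_i:=\dist(x_i,G)\in(0,R]$, such that the balls $B(x_i,r_i/10)$ are disjoint and the balls $B(x_i,r_i/2)$ cover $\{0<\dist(\cdot,G)\leq R\}$. Let $y_i\in G$ be a nearest point to $x_i$.

For each $i$ there are boundedly many $j$ with $r_j/r_i\in[\frac12,2]$ and $|\Phi(y_i)-\Phi(y_j)|\leq\max\{r_i,r_j\}$, because then $d(x_i,x_j)\lesssim r_i$. Choose colors $c(i)\in\{1,\dots,m\}$, with $m\lesssim1$, that differ for any such $i\neq j$. Let $e_0,\dots,e_m$ be the standard basis of $\RR^{m+1}$, and fix $\xi_*\in F$. In $\RR^k\times\RR^{m+1}\times\RR^n$, identify $F$ with $F\times\{0\}\times\{0\}$ and define
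$$D_i=\{\Phi(y_i)\}\times\{r_ie_{c(i)}\}\times B(0,r_i),\qquad\Pi=\{\xi_*\}\times\{Re_0\}\times\RR^n.$$

Let $E=F\cup\Pi\cup\bigcup_iD_i$. This set is closed, and by construction:
\begin{itemize}
\item $D_i\subset B(\Phi(y_i),2r_i)$ and $\dist(D_i,E\setminus D_i)\geq r_i/2$;
\item $E\setminus\Pi\subset B(\xi_*,CR)$ and $\dist(\Pi,E\setminus\Pi)\geq R$.
\end{itemize}

\begin{claim}
The set $E$ is $n$-regular.
\end{claim}
\begin{proof}
It suffices to show that the measure $\sigma=\Phi_*(\mu|_G)+\cH^n|_{E\setminus F}$ is $n$-regular. First let $\xi=\Phi(y)$ with $y\in G$. If $D_i$ meets $B(\xi,t)$, then $r_i\leq t$ and $d(x_i,y)\leq11t$. By disjointness of the balls $B(x_i,r_i/10)$, these $i$ satisfy $\sum r_i^n\lesssim t^n$. Hence $\sigma(B(\xi,t))\lesssim t^n$.

Conversely, let $t\leq R$. If $B(x_i,r_i/2)$ meets $B(y,t)$, then $r_i\leq2t$ and $D_i\subset B(\xi,Ct)$. These balls cover $B(y,t)\setminus G$, so $\sigma(B(\xi,Ct))\gtrsim\mu(B(y,t))\gtrsim t^n$. For larger radii, $\Pi$ gives the lower bound.

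Now let $\xi\in D_i$. A ball about $\xi$ of radius less than $r_i/2$ meets $E$ only in $D_i$. This disc also gives the lower bound for radii up to $4r_i$. The remaining bounds follow by comparison with balls about $\Phi(y_i)$. For $\xi\in\Pi$, the plane gives the lower bound, and the upper bound follows from the previous cases.
\end{proof}

\begin{claim}
The set $E$ satisfies the hypothesis on $\mathcal A_\epsilon$ in \textnormal{(\ref{LCV})}.
\end{claim}
\begin{proof}
Let $0<\epsilon<1$, and let constants depend on $\epsilon$. Fix a box $B(\xi_0,r)\times(0,r)$. Let $(\xi,t)\in\mathcal A_\epsilon$ lie in the box, with points $a,b$ as in (\ref{LCV}). By convexity, $a$ and $b$ are not both in $\Pi$, and not both in the same disc. There are three cases.

\textbf{(Case A)} $t\geq R/2$. The midpoint of $a$ and $b$ is within $CR$ of $\Pi$, so $t\lesssim R$. One of $a,b$ is outside $\Pi$, so $|\xi-\xi_*|\lesssim R$. Such $(\xi,t)$ have total measure $\lesssim R^n$, and they occur only if $r\geq R/2$.

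In the other cases $t<R/2$, so neither $a$ nor $b$ is in $\Pi$.

\textbf{(Case B)} One of $a,b$ lies in a disc $D_i$ with $r_i>\epsilon t/8$. Then $r_i/2\leq|a-b|\leq2t$, so $t\approx r_i$ and $\dist(\xi,D_i)\lesssim r_i$. For each $i$, such $(\xi,t)$ have measure $\lesssim r_i^n$. The discs involved lie in $B(\xi_0,Cr)$, so the total is $\lesssim r^n$.

\textbf{(Case C)} Otherwise, $a$ and $b$ are within $\epsilon t/4$ of points $\Phi(y)$ and $\Phi(z)$ of $F$. The midpoint of these two points is at distance at least $3\epsilon t/4$ from $F$. Hence $\epsilon t\leq|\Phi(y)-\Phi(z)|\leq3t$, and $(y,z)$ is $(\epsilon/50)$-bad.

Apply Lemma \ref{discretize} to the set of $(\epsilon/50)$-bad pairs. Then $(y,z)$ is close to a member $P$ of one of boundedly many sparse families, and we have $t\approx|P|$ and $|\xi-\Phi(y_P)|\lesssim|P|$. For each $P$, such $(\xi,t)$ have measure $\lesssim|P|^n$. Since $\Phi$ is bi-Lipschitz on $G$, the pairs involved lie in a ball of $X$ of radius $\lesssim r$. By Lemma \ref{badpairs}, the total is $\lesssim r^n$.
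\end{proof}

The set $F$ lies in $B(\xi_*,CR)$ and has $\cH^n(F)\gtrsim R^n$. Apply (\ref{LCV}) to this ball, with $\alpha$ so small that at most half of $F$ is removed. We obtain a compact subset of $F$, of measure $\gtrsim R^n$, that is bi-Lipschitz to a subset of $\RR^n$. Its preimage in $G$ is the required piece of $B$. No constant depends on $B$, so Proposition \ref{geometric} is proved.\qed

\section{Proof of Theorem \ref{main}}
Assume (a). Theorem \ref{upperbound} gives (b), with a bound that is uniform over $2L$-equivalent metrics. Proposition \ref{stretch} with $\tau=1$ then gives (c). Proposition \ref{geometric} shows that (c) implies (a).

For the last statement, take $f=f_0$ from Lemma \ref{function}, and let
$$\cM_j=\{\rho\in\cM:\|R_{\rho,f_0}\|\leq j\}.$$
For fixed $\delta$ and bounded functions $h_1,h_2$ of bounded support, $\langle T_\delta h_1,h_2\rangle$ depends continuously on $\rho$. Hence each $\cM_j$ is closed.

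Suppose that $\bigcup_j\cM_j$ is not meager. Then some $\cM_j$ has an interior point $\rho_0$, and so contains all metrics between $\rho_0$ and $(1+\tau)^2\rho_0$ for some $0<\tau\leq1$. By Proposition \ref{stretch}, for each $\epsilon$ the numbers $\Gap(\rho,\epsilon)$ are uniformly bounded over $\rho_0\leq\rho\leq(1+\tau)\rho_0$. Replacing the background metric $d$ by $\rho_0$ changes these numbers by a bounded factor. So Proposition \ref{geometric} shows that $(X,\rho_0)$, and hence $(X,d)$, is uniformly rectifiable. This proves the last statement.

Finally, (b) gives $\bigcup_j\cM_j=\cM$, which is not meager by Baire's theorem. Thus (b) implies (a).\qed

\section{Proof of Theorem \ref{dimone}}
Theorem \ref{upperbound} shows that (a) implies (b). Since $\mu$ is bounded by a multiple of Hausdorff content, (\ref{schul}) shows that (c) implies (a).

Assume (b). Apply the uniform boundedness principle to the linear functionals $f\mapsto\langle T_\delta h_1,h_2\rangle$, where $h_1,h_2$ are bounded, boundedly supported, and of unit $L^2$ norm. This gives $M$ such that $\|R_{d,f}\|\leq M\Lip f$ for all $f$. Constants may now depend on $M$. Fix a ball $B$ of radius $r$.

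\subsection{Counting clusters}
For $t\in2^{\mathbb Z}$, a \emph{$t$-cluster} is a class of the equivalence relation on $X$ generated by $d(p,q)\leq t$. Let $N(t)$ be the number of $t$-clusters, other than $X$, that are contained in $3B$. Let $\mathcal Q$ be the collection of all sets counted by some $N(t)$. For $Q\in\mathcal Q$ put $\gamma(Q)=\dist(Q,X\setminus Q)$. A $t$-cluster has $\gamma(Q)\geq t$, and \eqref{perfect} gives $\gamma(Q)\lesssim r$.

If $Q_1\subsetneq Q_2\subsetneq Q_3$ are members of $\mathcal Q$ at levels $t_1<t_2<t_3$, then $\gamma(Q_1)\leq t_2\leq\gamma(Q_3)/2$. The clusters containing $p$ but not $q$ are nested and have $\gamma(Q)\leq d(p,q)$. Consequently, every finite sum
$$f=\sum_Q\pm\gamma(Q)1_Q$$
over distinct members of $\mathcal Q$ is $8$-Lipschitz. Apply the corresponding operator to $1_{CB}$, with $C$ large, and average over the signs. This gives $\sum_Q\|h_Q\|_2^2\lesssim r$, where
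$$h_Q(p)=\gamma(Q)\int_{CB}\frac{1_Q(p)-1_Q(q)}{d(p,q)^2}\,d\mu(q).$$

Choose $y\in Q$ and $z\notin Q$ with $d(y,z)=\gamma(Q)$. The balls of radius $\gamma(Q)/2$ about $y$ and $z$ lie in $Q$ and in its complement, respectively. So $h_Q\gtrsim1$ on the first ball, and $\|h_Q\|_2^2\gtrsim\gamma(Q)$. We conclude that
\begin{equation}\label{clusters}
\sum_{t\in2^{\mathbb Z}}tN(t)\leq2\sum_{Q\in\mathcal Q}\gamma(Q)\lesssim r.
\end{equation}

\subsection{The curve}
Fix $\delta\in2^{\mathbb Z}$ with $\delta\leq r/2$, and let $Z$ be a maximal $\delta$-separated subset of $X$. We build a graph on $Z$, starting with no edges. Call a component \emph{inner} if all its vertices are in $2B$. There is one stage for each $t\in2^{\mathbb Z}\cap[\delta,r]$, in increasing order. At stage $t$, as long as some inner component is within $3t$ of a vertex outside it, join the two by a segment of length at most $3t$. Each new edge lowers the number of inner components by one.

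After stage $t$, an inner component is more than $3t$ away from the other vertices. The $t$-cluster of any of its vertices therefore stays within $\delta$ of its vertex set. These clusters lie in $3B$ and are distinct for distinct components, so at most $N(t)+1$ inner components remain. By \eqref{clusters}, the total length of all edges is at most
$$3\delta\,\#(Z\cap2B)+\sum_{t\leq r}6t\,(N(t)+1)\lesssim r.$$

At the end the inner components are $r$-separated, so there are boundedly many. Any other component with a vertex in $\frac32B$ has length at least $r/2$, so there are boundedly many of these as well. Joining them all gives a connected graph of length $\lesssim r$ that passes within $\delta$ of each point of $B$.

Traverse each edge twice to obtain a curve. All these curves lie in the closed convex hull of $5B$ in $\ell_\infty$, which is compact. Letting $\delta\to0$ and applying the Arzel\`a--Ascoli theorem gives (c).\qed

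\begin{thebibliography}{99}
\bibitem{AK} L. Ambrosio and B. Kirchheim, \emph{Rectifiable sets in metric and Banach spaces}, Math. Ann. 318 (2000).
\bibitem{BHS} D. Bate, M. Hyde and R. Schul, \emph{Uniformly rectifiable metric spaces: Lipschitz images, bi-lateral weak geometric lemma and corona decompositions}, arXiv:2306.12933.
\bibitem{Ch} M. Christ, \emph{A $T(b)$ theorem with remarks on analytic capacity and the Cauchy integral}, Colloq. Math. 60/61 (1990).
\bibitem{CMM} R. R. Coifman, A. McIntosh and Y. Meyer, \emph{L'int\'egrale de Cauchy d\'efinit un op\'erateur born\'e sur $L^2$ pour les courbes lipschitziennes}, Ann. of Math. 116 (1982).
\bibitem{Da91} G. David, \emph{Wavelets and singular integrals on curves and surfaces}, Lecture Notes in Math. 1465, Springer, 1991.
\bibitem{DJS} G. David, J.-L. Journ\'e and S. Semmes, \emph{Op\'erateurs de Calder\'on--Zygmund, fonctions para-accr\'etives et interpolation}, Rev. Mat. Iberoam. 1 (1985).
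\bibitem{DS91} G. David and S. Semmes, \emph{Singular integrals and rectifiable sets in $\RR^n$: au-del\`a des graphes lipschitziens}, Ast\'erisque 193 (1991).
\bibitem{DS93} G. David and S. Semmes, \emph{Analysis of and on uniformly rectifiable sets}, Math. Surveys Monogr. 38, Amer. Math. Soc., 1993.
\bibitem{DSc17} G. C. David and R. Schul, \emph{The Analyst's traveling salesman theorem in graph inverse limits}, Ann. Acad. Sci. Fenn. Math. 42 (2017); arXiv:1603.03077.
\bibitem{DSc21} G. C. David and R. Schul, \emph{A sharp necessary condition for rectifiable curves in metric spaces}, Rev. Mat. Iberoam. 37 (2021); arXiv:1902.04030.
\bibitem{FO} K. F\"assler and T. Orponen, \emph{Singular integrals on regular curves in the Heisenberg group}, J. Math. Pures Appl. 153 (2021).
\bibitem{FV} K. F\"assler and I. Y. Violo, \emph{On various Carleson-type geometric lemmas and uniform rectifiability in metric spaces: Part 1}, arXiv:2310.10519.
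\bibitem{GPR} L. Garc\'ia-Lirola, A. Proch\'azka and A. Rueda Zoca, \emph{A characterisation of the Daugavet property in spaces of Lipschitz functions}, J. Math. Anal. Appl. 464 (2018).
\bibitem{Ha07} I. Hahlomaa, \emph{Curvature integral and Lipschitz parametrization in $1$-regular metric spaces}, Ann. Acad. Sci. Fenn. Math. 32 (2007).
\bibitem{Jo88} P. W. Jones, \emph{Lipschitz and bi-Lipschitz functions}, Rev. Mat. Iberoam. 4 (1988).
\bibitem{Jo90} P. W. Jones, \emph{Rectifiable sets and the traveling salesman problem}, Invent. Math. 102 (1990).
\bibitem{MMV} P. Mattila, M. S. Melnikov and J. Verdera, \emph{The Cauchy integral, analytic capacity, and uniform rectifiability}, Ann. of Math. 144 (1996).
\bibitem{NTV} F. Nazarov, X. Tolsa and A. Volberg, \emph{On the uniform rectifiability of AD-regular measures with bounded Riesz transform operator: the case of codimension $1$}, Acta Math. 213 (2014).
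\bibitem{Sc07} R. Schul, \emph{Ahlfors-regular curves in metric spaces}, Ann. Acad. Sci. Fenn. Math. 32 (2007).
\bibitem{Sc09} R. Schul, \emph{Bi-Lipschitz decomposition of Lipschitz functions into a metric space}, Rev. Mat. Iberoam. 25 (2009).
\bibitem{St} E. M. Stein, \emph{Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}, Princeton Univ. Press, 1993.
\bibitem{Zi} S. Zimmerman, \emph{Singular integrals on $C^{1,\alpha}_{w^*}$ regular curves in Banach duals}, Ann. Funct. Anal. 13 (2022).
\end{thebibliography}

\end{document}
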